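# Special Lagrangians from arbitrary tropical hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yang Li constructed a special Lagrangian "pair of pants" in $T^*T^n$ near the standard tropical hyperplane. We show that every tropical hypersurface with full-dimensional Newton polytope, with arbitrary weights and singularities, is a limit of connected, embedded, real analytic special Lagrangians. Periodic tropical hypersurfaces give compact examples in flat Calabi–Yau tori. Over smooth tropical hypersurfaces, our submanifolds are everywhere exponentially close to Li's pairs of pants. The construction solves one global obstacle problem and doubles the gradient graph along the free boundary.

## 1. Introduction

Let $n\ge2$, let $V=\mathbb R^n$ be Euclidean space, and let $N\subset V$ be a lattice. We work in
$$X=(V/2N)\times V,\qquad \omega=\sum dx_j\wedge dy_j,\qquad \Omega=\bigwedge(dx_j+i\,dy_j).$$
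A linear change of coordinates puts each Euclidean structure on $T^*T^n$ considered in [Li] in this form, with $N$ the image of $\pi\mathbb Z^n$. Set
$$\theta=\frac{(n-1)\pi}{2},\qquad \mu=\cot\frac{\pi}{2n}.$$
All our special Lagrangians have phase $\theta$ and no boundary. The *amoeba* of a subset of $X$ is its projection to the $y$-space.

Given $A\subset N$ and $c:A\to\mathbb R$, write
$$\ell_a(y)=\langle a,y\rangle-c_a,\qquad \psi=\max_{a\in A}\ell_a,\qquad P=\operatorname{conv}A .$$
The *tropical hypersurface* $\Gamma$ is the corner locus of $\psi$. We consider two kinds.

- $\Gamma$ is *finite* if $A$ is finite.
- $\Gamma$ is *periodic* if $A=N$ and $c-q$ is periodic under a finite-index sublattice $N'\subset N$, for some quadratic polynomial $q$ with Hessian $Q>0$.

We call $\Gamma$ *smooth* if the domains of linearity of the Legendre transform $\psi^*$ are unimodular simplices.

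If a facet $F$ of $\Gamma$ separates the slopes $a,b$, its weight is the lattice length of $a-b$. The measure $2\Delta\psi$ has density $2|a-b|$ on $F$. This is the weight times the length of the closed geodesic of $V/2N$ normal to $F$.

### Known results

Lagrangians near tropical hypersurfaces, without the special condition, were constructed by Matessi [Ma] for $n\le3$ and by Hicks [H] in general.

Li [Li] constructed an embedded special Lagrangian within bounded distance of $\Gamma$ when $P$ is a unimodular simplex. He proved that this pair of pants is homeomorphic to the real blow-up of the coamoeba, has bounded geometry, and is exponentially asymptotic to products of lower-dimensional pairs of pants with $\mathbb R$. He left open whether the homeomorphism is a diffeomorphism [Li, end of §3.4].

Chiu, Li and Lin [CLL] used gluing to realise locally planar tropical *curves* with unit weights. A compactness converse for curves is proved in [Li2]. The realisation of tropical varieties of dimension $2\le m\le n-1$ is listed as open in [CLL, §1]. To my knowledge, the only hypersurfaces previously realised for $n\geq 3$ come from Li's example or from curves, by products and finite covers.

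Compact non-flat special Lagrangians in flat tori were obtained by Lee [Lee] in a different regime, by inserting small necks.

### New results

The main theorem solves the realisation problem for hypersurfaces.

**Theorem A.** *Let $\Gamma$ be a finite tropical hypersurface with $\dim P=n$, or a periodic tropical hypersurface. For every $t>0$ (every large $t$ in the periodic case) there is a connected, properly embedded, real analytic special Lagrangian $L_t\subset X$ with the following properties.*

*(a) The Hausdorff distance between the amoeba of $L_t$ and $t\Gamma$ is at most a constant $C_0$ independent of $t$. In the finite case one can take $C_0=(\mu+1)\max_P|x|$.*

*(b) As $t\to\infty$, the push-forward of $t^{1-n}\mathcal H^n|_{L_t}$ under $(x,y)\mapsto y/t$ converges weakly to $2\Delta\psi$.*

*(c) Suppose $\Gamma$ is smooth and $t$ is large. Over every unit ball of $V$, $L_t$ is a normal graph over part of a translate of Li's pair of pants for one of the simplices. The graph has $C^k$ norm at most $C_ke^{-t/C}$.*

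*(d) In the periodic case, $L_t$ descends to a compact embedded special Lagrangian in the flat torus $\mathbb C^n/(2N+(1+itQ)N')$. It is diffeomorphic to the connected sum of two copies of $T^n$ and $[N:N']-1$ copies of $S^1\times S^{n-1}$.*

We now describe the construction. For a symmetric matrix $M$ with eigenvalues $\lambda_j$, put $\Theta(M)=\sum\arctan\lambda_j$. Thus $\Theta(\mu I)=\theta$.

A *competitor* for $(A,c)$ is a convex function $v:V\to\mathbb R$ with $\Theta(D^2v)\ge\theta$ in the viscosity sense and $v\le c$ on $A$. We call $(A,c)$ *admissible* if $A$ is finite and nonempty or $A=N$, and some quadratic polynomial $q_0$ is a competitor. The last condition is automatic for finite $A$. Define
$$u=\sup\{v: v\text{ is a competitor}\},\qquad \phi=u^*,\qquad K_a=\{\phi=\ell_a\},$$
$$A^\circ=\{a\in A:\operatorname{int}K_a\neq\emptyset\},\qquad U=V\setminus\bigcup_{a\in A^\circ}K_a .$$

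For $a\in A^\circ$, let $S_a$ be the set of unit vectors pointing from $a$ into $\operatorname{int}P$. Form an analytic manifold $\mathbb D(P,A^\circ)$ from two copies $P_\pm$ of $\operatorname{int}P\setminus A^\circ$ and the sets $S_a$. The charts near $S_a=\{r=0\}$ are $(r,\nu)\in\mathbb R\times S_a$, where for $r\ne0$ the pair $(r,\nu)$ denotes $a+|r|\nu\in P_{\operatorname{sign}r}$. For a unimodular simplex and its vertices, this is the real blow-up of the coamoeba.

**Theorem B.** *Let $(A,c)$ be admissible, with $\dim P=n$. Then $\phi\in C^1(V)$, and*
$$L=\{(\pm D\phi(y),y):y\in\overline U\}\subset X$$
*is the image of a proper, real analytic, special Lagrangian immersion $\tilde L\to X$. Moreover:*

*(a) The sets $K_a$ are convex and disjoint. For $a\in A^\circ$, the hypersurface $\partial K_a$ is real analytic with strictly positive principal curvatures.*

*(b) The map $D\phi$ on the two sheets extends to an analytic diffeomorphism $\tilde L\to\mathbb D(P,A^\circ)$.*

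*(c) The only self-intersections are transverse double points, one for each point of $(N\cap\operatorname{int}P)\setminus A^\circ$.*

*(d) If $A$ is finite, then $A^\circ$ contains the vertices of $P$. The amoeba $\overline U$ contains $\Gamma$ and lies within distance $\frac\mu2\operatorname{diam}P$ of it.*

*(e) If $A$ consists of $0$ and a basis of $N$, and $c=0$, then $L$ is Li's pair of pants.*

In particular, Li's homeomorphism is an analytic diffeomorphism.

For the asymptotic statement, call $(A',c')$ *separated* if $A'=P'\cap N$ for a lattice polytope $P'$ and $c'-\frac{\mu+1}2|\cdot|^2$ is the restriction of a convex function. We allow $\dim P'<n$. In that case $L'$ is the product of a lower-dimensional example with a Euclidean space (see §5). Primes denote the objects attached to $(A',c')$.

**Theorem C.** *Let $(A',c')$ be separated.*

*(a) $L'$ is embedded and has bounded geometry, uniformly in $c'$. That is, in the ball of radius $r$ about any of its points, $L'$ is a graph over its tangent plane with $C^k$ norm at most $C_k$. Here $r$ and the $C_k$ depend only on $N$ and $P'$.*

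*(b) Let $(A,c)$ be an admissible extension of $(A',c')$ with $\phi-\psi\le E$. Suppose $\psi=\psi'$ on $B(y_0,R)$ with $R\ge C$. Then over $B(y_0,1)$, $L$ is a normal graph over part of $L'$ with $C^k$ norm at most $C_ke^{-R/C}$. Here $C$ and the $C_k$ depend only on $N,P',E$.*

Taking $P'$ to be a facet of $P$ extends Li's exponential asymptotics to all Newton polytopes. We do not treat higher codimension, other phases, or non-flat ambient metrics.

### Sources of ideas

For $n=2$ the equation for $\phi$ is $\det D^2\phi=1$. Up to scaling, Ronkin functions of Harnack curves satisfy it on their amoebas [MR, KOS], and this suggested the construction. Polyhedral obstacles for the Monge–Ampère equation appear in [Mo, MoR], and its free boundaries are studied in [HTW]. Doubling by reflection, and proving smoothness through tangent cones, come from [Li]. The parametrisation of gradient graphs by $x+y$ is Minty's, and is also known as the Lewy–Yuan rotation.

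## 2. Tools

The function $\Theta$ is strictly increasing, and it is concave on positive semidefinite matrices. For $M>0$ we have $\Theta(M)+\Theta(M^{-1})=n\pi/2$. If $\Theta(M)\ge\theta$, the two smallest eigenvalues satisfy $\arctan\lambda_1+\arctan\lambda_2\ge\pi/2$. Hence
$$\Theta(M)\ge\theta\quad\Longrightarrow\quad M>0,\quad\lambda_1\lambda_2\ge1,\quad\Theta(M^{-1})\le\pi/2. \tag{1}$$

**Lemma 1.** *A convex function $w$ satisfies $\Theta(D^2w)\ge\alpha$ in the viscosity sense if and only if its Alexandrov Hessian does so almost everywhere. In that case its mollifications satisfy the same inequality.*

*Proof.* The viscosity inequality gives the pointwise one wherever $w$ is twice differentiable. Conversely, the singular part of the measure $D^2w$ is positive semidefinite. So monotonicity and Jensen's inequality pass the almost-everywhere inequality to the mollifications. These converge locally uniformly to $w$, which gives the viscosity inequality. ∎

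We use the following theorem of Chen, Shankar and Yuan [CSY, Theorem 1.1].

**(R)** *A convex viscosity solution of $\Theta(D^2w)=\mathrm{const}$ on a ball is real analytic there.*

The special Lagrangian calibration [HL] of phase $\theta$ is
$$\beta=\operatorname{Re}(e^{-i\theta}\Omega)=\operatorname{Im}\bigwedge(dy_j+i\,dx_j).$$
The isometry $\sigma(x,y)=(-x,y)$ satisfies $\sigma^*\beta=-\beta$. A smooth graph $x=Dw(y)$, oriented by $y$, is calibrated if $\Theta(D^2w)=\pi/2$.

A *calibrated cycle* is a locally integral current without boundary that is calibrated by $\beta$. Its mass measure is $\chi\mapsto T(\chi\beta)$, so mass measures converge whenever calibrated cycles do. We use three standard consequences of the monotonicity formula, Allard's theorem and elliptic regularity [S, Mor].

**(G1)** A calibrated cycle is stationary. At a point of its support, every blow-up sequence subconverges to a nonzero calibrated cone.

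**(G2)** If one such cone is a plane of multiplicity one, then near that point the cycle is an analytic submanifold tangent to that plane.

**(G3)** Suppose calibrated cycles converge to an embedded submanifold of multiplicity one, possibly empty. Then on compact sets they are eventually normal graphs over it, and they converge smoothly.

**Gradient graphs.** For convex $w:V\to\mathbb R$, let $G_w=\{(x,y):x\in\partial w(y)\}$. This set is monotone: $\langle x-x',y-y'\rangle\ge0$ for any two of its points. It is parametrised bijectively by $z=x+y\in V$, where $y(z)$ minimises $w(y)+\frac12|y-z|^2$. Both $x(z)$ and $y(z)$ are $1$-Lipschitz.

Thus $G_w$, oriented by $z$, is a locally integral current without boundary. Where $w$ is smooth, this orientation agrees with the one given by $y$. If $w_j\to w$ locally uniformly, so do the parametrisations, and hence $G_{w_j}\to G_w$ as currents. Projecting to $X$, we define the cycle
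$$T_w=G_w-\sigma_*G_w .$$
It also depends continuously on $w$.

## 3. The obstacle problem

Let $(A,c)$ be admissible. Adding a multiple of $\operatorname{dist}(\cdot,P)$ to $q_0$ shows that $u=+\infty$ outside $P$. On $P$, the function $u$ is finite, convex and lower semicontinuous, hence continuous [R, Theorem 10.2].

We have $\psi\le\phi\le q_0^*$, so $\phi$ is finite. The sets $K_a$ are closed and convex, and they form a locally finite family.

For finite $A$ and $d=\operatorname{diam}P$,
$$0\le\phi-\psi\le\tfrac\mu2d^2. \tag{2}$$
Indeed, for $y\in V$ and $a\in A$, the function $\langle x,y\rangle-\psi(y)+\frac\mu2(|x-a|^2-d^2)$ is a competitor.

Let $\mathcal W$ be the class of locally uniform limits of smooth convex functions $w:V\to\mathbb R$ with $\Theta(D^2w)\le\pi/2$. Its members satisfy this inequality in the viscosity sense.

**Proposition 2.** *The function $\phi$ belongs to $\mathcal W$. On $\{\phi>\psi\}$ it is analytic and satisfies $\Theta(D^2\phi)=\pi/2$. Also, $u$ is a locally uniform limit on $P$ of smooth functions $\tilde v_j:V\to\mathbb R$ with $\Theta(D^2\tilde v_j)\ge\theta$.*

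*Proof.* The maximum of two competitors is a competitor. By Lindelöf's theorem there are therefore competitors $q_0\le v_j\uparrow u$. By Dini's theorem the convergence is locally uniform on $P$.

The decreasing limit of the $v_j^*$ is a finite convex function whose conjugate is $\sup v_j=u$. So $v_j^*\to\phi$ locally uniformly.

Mollify $v_j$ with an even kernel to get $\tilde v_j\ge v_j\geq q_0$. At sufficiently small scales, both convergence statements persist. By Lemma 1 and (1), $\tilde v_j^*$ is smooth with $\Theta(D^2\tilde v_j^*)\le\pi/2$. Thus $\phi\in\mathcal W$.

By (R), it remains to show that $\Theta(D^2\phi)\ge\pi/2$ in the viscosity sense on $\{\phi>\psi\}$. Suppose that $\phi(y_0)>\psi(y_0)$, and that a quadratic with gradient $x_0$ and Hessian $H$ touches $\phi$ from above at $y_0$, with $\Theta(H)<\pi/2$. Increasing $H$ slightly, we may assume $H>0$. Testing the Legendre transform at $y_0+H^{-1}(x-x_0)$ gives
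$$u(x)\ge\langle x,y_0\rangle-\phi(y_0)+\tfrac12\langle H^{-1}(x-x_0),x-x_0\rangle$$
for $x$ near $x_0$. Equality holds at $x_0$, since $x_0\in\partial\phi(y_0)$.

Choose $S<H^{-1}$ with $\Theta(S)>\theta$, and put
$$p(x)=\langle x,y_0\rangle-\phi(y_0)+\tfrac12\langle S(x-x_0),x-x_0\rangle+\delta .$$
Choose a small ball $B$ about $x_0$, and then a small $\delta>0$. We have $p<u$ on $\partial B$ and $p(x_0)>u(x_0)$. We also have $p(x)\le\langle x,y_0\rangle-\psi(y_0)$ on $B$, so $p\le c$ on $A\cap B$.

By compactness, $v_j>p$ on $\partial B$ for large $j$. Replacing $v_j$ by $\max(v_j,p)$ inside $B$ gives a competitor that exceeds $u$ at $x_0$. This is a contradiction. ∎

**Lemma 3.** *Let $a\in A$.*

*(i) If $\Theta(S)\ge\theta$ and $\ell_a(y)-\ell_b(y)\ge\frac12\langle S(b-a),b-a\rangle$ for all $b\in A$, then $y\in K_a$.*

*(ii) Suppose $c=g+p$ on $A$, where $g$ is convex on $P$ and $p$ is quadratic with $\Theta(D^2p)>\theta$. Then $\partial g(a)+Dp(a)\subset\operatorname{int}K_a$.*

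*Proof.* In (i), the function $v(x)=c_a+\langle y,x-a\rangle+\frac12\langle S(x-a),x-a\rangle$ is a competitor. So $\phi(y)\le v^*(y)=\ell_a(y)$.

In (ii), let $y\in\partial g(a)+Dp(a)+e$. Then
$$\ell_a(y)-\ell_b(y)\ge\tfrac12\langle D^2p\,(b-a),b-a\rangle-|e||b-a|.$$
Nonzero lattice vectors have length bounded below. So for small $|e|$, part (i) applies with $S=D^2p-\epsilon I$. ∎

For the rest of this section and in §4, assume $\dim P=n$. The next lemma is a boundary version of the classical two-dimensional strict convexity theorem of Alexandrov and Heinz, proved by a known integration argument.

**Lemma 4.** *The function $\phi$ is $C^1$.*

*Proof.* Otherwise some $\partial\phi(y_0)$ contains a segment. After subtracting an affine function, $u\ge0$ everywhere and $u=0$ on this segment.

Choose a nondegenerate parallelogram $\{x_0+se+tf:|s|\le2,\ 0\le t\le1\}$ in $P$ whose side $t=0$ lies in the segment. By convexity, $0\le u\le Ct$ on it. The approximations $\tilde v_j$ are convex in $s$, so
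$$\int_{-1}^1\partial_s^2\tilde v_j\,ds\le \tilde v_j(2,t)-\tilde v_j(1,t)+\tilde v_j(-2,t)-\tilde v_j(-1,t)\le2Ct+o(1).$$
By (1), $\partial_s^2\tilde v_j\cdot\partial_t^2\tilde v_j\ge|e\wedge f|^2$. The Cauchy–Schwarz inequality then gives
$$\int_{-1}^1\partial_t^2\tilde v_j\,ds\ge\frac{4|e\wedge f|^2}{2Ct+o(1)}.$$
So the convex function $m(t)=\int_{-1}^1u\,ds$ satisfies $m''\ge\kappa/t$ as a distribution on $(0,1)$, for some $\kappa>0$. Hence $m'(t)\to-\infty$ as $t\downarrow0$. This contradicts $m\ge0=m(0)$. ∎

It follows that $K_a=(D\phi)^{-1}(a)=\partial u(a)$ whenever $K_a\ne\emptyset$. In particular the $K_a$ are disjoint, $U$ is open, and $\partial U=\bigcup_{a\in A^\circ}\partial K_a$.

**Proposition 5.** *On $U$, the function $\phi$ is analytic with $\Theta(D^2\phi)=\pi/2$. On $\operatorname{int}P\setminus A^\circ$, the function $u$ is analytic with $\Theta(D^2u)=\theta$. The maps $D\phi$ and $Du$ are inverse diffeomorphisms between these two sets.*

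*Proof.* The sets $U$ and $\{\phi>\psi\}$ differ by a null set. So Proposition 2, Lemma 1 and (R) give the first statement.

Let $y_0\in U$ and $x_0=D\phi(y_0)$. Then $x_0\in P\setminus A^\circ$, and the closed set $\partial u(x_0)=(D\phi)^{-1}(x_0)$ lies in $U$.

Suppose $x_0\in\partial P$, and let $\nu$ be an outer normal there. Then $\partial u(x_0)$ contains the ray $y_0+\mathbb R_{\ge0}\nu$. Since $\partial u(x_0)$ is closed and $D\phi$ is analytic near it, it contains the whole line. Thus
$$u(x)\ge u(x_0)+\langle y_0-t\nu,x-x_0\rangle\quad\text{for all }t,$$
which is impossible for $x\in\operatorname{int}P$. Every interior point has a subgradient, so $D\phi(U)=\operatorname{int}P\setminus A^\circ$.

By Proposition 2, $\Theta(D^2u)\ge\theta$ in the viscosity sense on $\operatorname{int}P$. Suppose a quadratic $p$ with $\Theta(D^2p)>\theta$ touches $u$ from below at $x_0\in\operatorname{int}P\setminus A^\circ$. Then $y_0=Dp(x_0)\in\partial u(x_0)\subset U$. For $y$ near $y_0$, the point $x=D\phi(y)$ is near $x_0$. Therefore
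$$\phi(y)=\langle x,y\rangle-u(x)\le p^*(y),$$
with equality at $y_0$. This gives $\Theta(D^2\phi(y_0))<\pi/2$, a contradiction. So $u$ is a viscosity solution, and (R) finishes the proof. ∎

## 4. Doubling: proof of Theorem B

The graph $G_\phi$ consists of $L_+=\{(D\phi(y),y):y\in U\}$ and the sets $\{a\}\times K_a$ for $a\in A^\circ$. Since $a\equiv-a$ modulo $2N$, the involution $\sigma$ fixes the latter sets pointwise, and they cancel in $T_\phi$. Hence
$$T_\phi=[L_+]-\sigma_*[L_+].$$
This is a calibrated cycle with support $L$. Write $L_-=\sigma(L_+)$.

Translating $A$ by a lattice vector, or adding an affine function to $c$, only translates $T_\phi$. To study a point of $\{a\}\times\partial K_a$ with $a\in A^\circ$, we may therefore assume that it is the origin. Write $K=K_0$.

**Proposition 6.** *Near the origin, $L$ is an analytic submanifold. Its tangent plane there is $\mathbb R\xi\times\xi^\perp$ for some $\xi\ne0$.*

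*Proof.* Since $D\phi$ is continuous, near the origin $T_\phi$ lifts to $G_\phi-\sigma_*G_\phi$ in $V\times V$. Take a blow-up sequence. The dilated graphs have uniformly Lipschitz parametrisations by $z=x+y$. So a subsequence converges to a monotone set $G$, again parametrised by $z\in V$. By (G1) we may assume that $T=G-\sigma_*G$ is a nonzero calibrated cone.

*Step 1: the two sheets lie in opposite half-spaces.* For $k$ in the cone $\bigcup_{r>0}rK$ we have $(0,k)\in G$. Monotonicity and scaling of $k$ give $\langle x,k\rangle\le0$ on $G$. Choose $e$ with $-e\in\operatorname{int}K$. Then for some $\epsilon>0$,
$$h:=\langle e,x\rangle\ge\epsilon|x|\quad\text{on }G. \tag{3}$$
Thus $T=[G^+]-\sigma_*[G^+]$, where $G^+=G\cap\{h>0\}=\operatorname{spt}T\cap\{h>0\}$. The set $G^+$ is a nonempty cone, and it is stationary in $\{h>0\}$.

*Step 2: $G^+$ is connected.* It is parametrised by $V\setminus Z$, where
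$$Z=\{k:(0,k)\in G\}=\{k:\langle x,y-k\rangle\ge0\text{ for all }(x,y)\in G\}.$$
For the second equality, use monotonicity in one direction, and test with the point where $x+y=k$ in the other.

So $Z$ is convex. It is a cone different from $V$, because $G^+$ is a nonempty cone. It contains a neighbourhood of $-e$, so $e\notin Z$. If $(1-t)z+te\in Z$ with $0\le t<1$, then adding $-te$ shows that $z\in Z$. Hence $V\setminus Z$ is star-shaped about $e$.

*Step 3: $x/h$ is constant on $G^+$.* Fix $e'\in V$, put $g=\langle e',x\rangle$, and consider the rotation field $W=(he'-ge,0)$. Its divergence along any plane is zero. It is orthogonal to the position vector. Its component tangent to $G^+$ is $h^2\nabla(g/h)$, where $\nabla$ is the tangential gradient.

Let $\eta\ge0$ be a smooth radial function with compact support. Let $\chi$ be a smooth nondecreasing function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Since $G^+$ is a cone, $\langle\nabla\eta,W\rangle=0$ almost everywhere. Stationarity, applied to $\eta\,\chi(h/\delta)(g/h)W$, gives
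$$\int_{G^+}\eta\,\chi(h/\delta)\,h^2|\nabla(g/h)|^2=-\int_{G^+}\eta\,\frac gh\,\frac{\chi'(h/\delta)}{\delta}\,\langle\nabla h,W\rangle .$$
By (3), $|g|+|W|\le Ch$ on $G^+$. So the right side is bounded by $C\int_{G^+\cap\{0<h\le2\delta\}}\eta$, which tends to zero with $\delta$. Hence $\nabla(g/h)=0$ almost everywhere. Since $G^+$ is a connected Lipschitz manifold, $x/h$ is a constant vector $\xi\neq 0$.

*Step 4: conclusion.* Almost every tangent plane of $G^+$ is a Lagrangian plane inside $\mathbb R\xi\times V$. Such a plane is the sum of $\{0\}\times\xi^\perp$ and a real line in $\mathbb C\xi$. It is calibrated only if that line is $\mathbb R\xi\times\{0\}$.

So $\langle\xi,y\rangle$ is constant on the cone $G^+$, and hence zero. Therefore $T$ is the plane $\mathbb R\xi\times\xi^\perp$ with multiplicity one. Now apply (G2). ∎

To control the curvature of $\partial K$ we need a differential inequality of the kind used in [CWY, CSY].

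**Lemma 7.** *Let $b=\arctan\lambda_{\min}(D^2\phi)>0$, regarded as a function on $L_+$. At each point, $b$ is touched from above by a smooth function whose Laplacian on $L_+$ is nonpositive at that point.*

*Proof.* Use $x$ as coordinates, so that $b=\pi/2-\arctan\lambda_{\max}(D^2u)$. The induced metric is $g=I+(D^2u)^2$. The coordinates are harmonic by minimality, so $\Delta=g^{ij}\partial_i\partial_j$.

At the given point, diagonalise $D^2u$ with $\lambda_1$ the largest eigenvalue. Differentiating $\Theta(D^2u)=\theta$ twice in $x_1$, and using $\lambda_i>0$, gives
$$\Delta u_{11}=\sum_{i,j}\frac{2\lambda_i\,u_{ij1}^2}{(1+\lambda_i^2)(1+\lambda_j^2)}\ge\frac{2\lambda_1}{1+\lambda_1^2}|\nabla u_{11}|^2 .$$
This says that $\Delta\arctan u_{11}\ge0$ at the point. The required function is $\pi/2-\arctan u_{11}$. ∎

**Proof of Theorem B(a).** Rotate so that $\xi$ is along the last axis. Put $s=x_n$ and $y'=(y_1,\dots,y_{n-1})$. These are analytic coordinates on $L$ near the origin, and $\sigma$ acts by $s\mapsto-s$. So $L$ is locally given by
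$$x=s\,(\zeta(s,y'),1),\qquad y_n=\gamma(s,y'), \tag{4}$$
with $\zeta$ and $\gamma$ analytic and even in $s$.

Locally $L\cap\{x=0\}=\{0\}\times\partial K$. Hence $\partial K$ is the analytic graph $y_n=\gamma_0(y'):=\gamma(0,y')$. The two sides of $\{s=0\}$ are $L_+$ and $L_-$, and we orient the last axis so that $L_+=\{s>0\}$. The Lagrangian condition at $s=0$ reads
$$\zeta(0,y')=-D\gamma_0(y').$$

The metric of $L$ is smooth across $s=0$. By Lemma 7, $b$ minus a strictly subharmonic smooth function has no interior minimum. So Hopf's barrier argument, in a coordinate ball of $\{s>0\}$ tangent at the origin, gives $b(s,0)\ge\kappa s$ for some $\kappa>0$ and all small $s>0$.

Thus $\langle dx,dy\rangle\ge\kappa s|dy|^2$ on the tangent space at $(s,0)$. Apply this to vectors in the $y'$-directions, divide by $s$, and let $s\downarrow0$. By (4),
$$-D^2\gamma_0(0)=D_{y'}\zeta(0,0)\ge\kappa I. \tag{5}$$
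This proves (a).

**The immersion, and (c).** Let $\tilde L$ be the double of $\overline U$ along $\partial U$. Use the charts $y$ on the two copies of $U$, and the charts $(s,y')$ along $\partial U$. The natural map $\tilde L\to X$ is an analytic special Lagrangian immersion. It is proper because $y$ is proper on $\tilde L$.

The two sheets meet over $y\in U$ exactly when $D\phi(y)\in N$. There their tangent planes are $dx=\pm D^2\phi\,dy$, which are transverse because $D^2\phi>0$. Proposition 5 now gives (c).

**Proof of (b).** Away from $\partial U$, use Proposition 5. In the chart (4), the map to $\mathbb D(P,A^\circ)$ is
$$r=s\,|(\zeta,1)|,\qquad\nu=\frac{(\zeta,1)}{|(\zeta,1)|}.$$
By (5), this is an analytic local diffeomorphism.

For $k\in K$ we have $\langle x,y-k\rangle\ge0$ on $L_+$. Dividing by $s$ and letting $s\downarrow0$ shows that on $\partial K$ the map is the outer Gauss map. We must show that it is a bijection onto $S_0$.

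It is injective by convexity and (a). Its image is open in the sphere and lies in the closed tangent cone of $P$ at $0$. So the image lies in $S_0$.

Conversely, let $\nu\in S_0$. For some $\epsilon>0$ we have $\epsilon\nu'\in P$ whenever $|\nu'-\nu|\le\epsilon$. For $k\in K=\partial u(0)$,
$$\epsilon\langle\nu',k\rangle\le u(\epsilon\nu')-u(0)\le C.$$
So $\langle\nu,k\rangle+\epsilon|k|$ is bounded above on $K$. Hence $\langle\nu,\cdot\rangle$ attains its maximum on $K$, and $\nu$ is an outer normal.

**Proof of (d).** A point of $\Gamma\cap K_a$ would also lie in a second set $K_b$. So $\Gamma\subset U$.

Suppose $\operatorname{dist}(y,\Gamma)>\frac\mu2\operatorname{diam}P$ and $\psi(y)=\ell_a(y)$. Then $\ell_a(y)-\ell_b(y)\ge\frac\mu2|a-b|^2$ for all $b\in A$. Lemma 3(i), applied to $y$ and to nearby points, gives $y\in\operatorname{int}K_a$. Such points $y$ exist for every vertex $a$ of $P$.

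**Proof of (e).** Li's potential is convex and continuous on the simplex $P$ and vanishes at the vertices. It is a smooth solution of $\Theta=\theta$ in the interior, and it has no subgradient at boundary points other than the vertices [Li, §§2.4, 2.6]. By (d) and Proposition 5, $u$ has the same properties.

Let $u_1,u_2$ be two functions with these properties. Move the origin into $\operatorname{int}P$, and for $0<r<1$ put
$$v(x)=r^{-2}u_1(rx)+(1-r)|x|^2 .$$
This function is smooth and convex near $P$, with $\Theta(D^2v)>\theta$. So the minimum of $u_2-v$ on $P$ is not attained in the interior. At a minimum point, $Dv$ is a subgradient of $u_2$, so that point is a vertex. Letting $r\to1$ gives $u_2\ge u_1$, and by symmetry $u_1=u_2$.

Both submanifolds are the closure of the union of the gradient graph of this potential and its reflection. ∎

## 5. Locality: proof of Theorem C

**Lemma 8.** *Let $w\in\mathcal W$ have all its subgradients in a ball of radius $d$. Let $\varphi$ be continuous on $\overline B(y_0,R)$, with $\varphi-w\le E$. Suppose that $\varphi$ is smooth and $\Theta(D^2\varphi)=\pi/2$ wherever $\varphi>w$. Then*
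$$\varphi(y_0)-w(y_0)\le2E\cdot2^{-R/R_0},$$
*where $R_0$ depends only on $n,d,E$.*

*Proof.* Subtracting a linear function from both functions, we may assume that $w$ is $d$-Lipschitz. For $0<\delta\le1$, let
$$w_\delta(y)=\min_z\Big(w(z)+\frac{|y-z|^2}{2\delta}\Big)\ge w(y)-\frac{\delta d^2}2 .$$
For a smooth convex function, this operation replaces each Hessian eigenvalue $\lambda$ by $\lambda/(1+\delta\lambda)$.

If all $\lambda\le\tan\frac\pi{4n}$, then $\Theta\le\pi/4$. Otherwise the largest term of $\Theta$ drops by $\arctan(\lambda^{-1}+\delta)-\arctan\lambda^{-1}$, which is at least a dimensional constant times $\delta$. So the bound $\Theta\le\pi/2$ improves to $\Theta\le\pi/2-\kappa\delta$, with $\kappa=\kappa(n)>0$.

Since $\arctan$ is $1$-Lipschitz, approximation of $w$ now shows that
$$\bar w=w_\delta+\frac{\delta d^2}2+\frac{\kappa\delta}{4n}|y-y_1|^2\ \ge\ w$$
satisfies $\Theta(D^2\bar w)\le\pi/2-\kappa\delta/2$ in the viscosity sense, for any $y_1$.

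Put $R_0^2=4n\max(1,E,d^2)/\kappa$. Let $B=\overline B(y_1,R_0)\subset\overline B(y_0,R)$, and suppose $m=\max_B(\varphi-w)>0$. Take $\delta=4nm/(\kappa R_0^2)\le1$. Then $\bar w\ge w+m\ge\varphi$ on $\partial B$.

At a positive interior maximum of $\varphi-\bar w$, the function $\varphi$ would be a smooth test function with $\Theta=\pi/2$. This is impossible. So $\varphi\le\bar w$ on $B$, and
$$(\varphi-w)(y_1)\le\delta d^2/2\le m/2 .$$
Iterate this estimate $\lfloor R/R_0\rfloor$ times. ∎

Suppose $(A,c)$ extends finite data $(A',c')$. Every competitor for $c$ is one for $c'$, so $\psi'\le\phi'\le\phi$. If $\phi-\psi\le E$ and $\psi=\psi'$ on $B(y_0,R)$, then Proposition 2 and Lemma 8 give
$$0\le\phi-\phi'\le Ce^{-R/C}\quad\text{on }B(y_0,R/2), \tag{6}$$
where $C$ depends only on $n$, $E$ and $\operatorname{diam}P'$.

**Lower-dimensional data.** For all admissible data, we define $L=\operatorname{spt}T_\phi$. Suppose $k=\dim P<n$. Translate so that $0\in A$, and let $V_0=\operatorname{span}A$.

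If $k\ge2$, perform the construction in $V_0$ with the lattice $N\cap V_0$, and pull the resulting function back to $V$ by orthogonal projection. Call the pull-back $\tilde\phi$. If $k\le1$, put $\tilde\phi=\psi$.

Both $\phi$ and $\tilde\phi$ are Lipschitz, belong to $\mathcal W$, lie between $\psi$ and $\psi+C$, and solve the equation where they exceed $\psi$. Lemma 8, applied in both directions with $R\to\infty$, gives $\phi=\tilde\phi$. So $T_\phi$ is a calibrated cycle, described as follows.

- For $k\ge2$, it is the $k$-dimensional example times the $y$-space $V_0^\perp$.
- For $k=1$, it is the product of a closed geodesic of $V/2N$ with the parallel hyperplanes of $\Gamma$, counted with their weights.
- For $k=0$, it is zero.

In every case, each point of $G_\phi$ with $x\notin N$ projects into $L$.

For separated data, $T_\phi$ is embedded with multiplicity one. When $\dim P\ge2$, this follows from Theorem B(c) and Lemma 3(ii), with $g$ chosen piecewise linear. When $\dim P=1$, the sequence $c$ is strictly convex, so all weights are one.

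**Proof of Theorem C.** *Compactness.* Take any sequence of separated data $(A',c_j')$ and any points $y_j\in V$. Adding affine functions to $c'_j$, we may assume that $y_j=0$ and $\min c_j'=0$. Along a subsequence, $c_j'\to c_\infty\in[0,\infty]^{A'}$.

Let $A_\infty$ be the set where $c_\infty$ is finite. The convexity inequalities pass to the limit. So $A_\infty=N\cap\operatorname{conv}A_\infty$, and $(A_\infty,c_\infty)$ is separated.

The obstacles of $c_j'$ and $c_j'|_{A_\infty}$ agree on balls about $0$ whose radii tend to infinity. Also, changing the coefficients by at most $\epsilon$ changes $\phi$ by at most $\epsilon$. So (2) and (6) give $\phi_j'\to\phi_\infty$ locally uniformly.

By (G3), $L_j'$ converges smoothly with multiplicity one to the embedded submanifold $L_\infty$. The torus $V/2N$ is compact and the sequence was arbitrary, so (a) follows.

Now suppose that we also have extensions $(A_j,c_j)$ as in (b), with centres $y_j$ and radii $R_j\to\infty$. By (6), $\phi_j\to\phi_\infty$ too. So $L_j$ and $L'_j$ converge smoothly to the same limit.

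It follows that for $R\ge C$, the part of $L$ over $B(y_0,4)$ is the graph of a normal field $\mathbf n$ over $L'$. This field has small $C^1$ norm and uniformly bounded $C^k$ norms.

*The rate.* Let $\epsilon=Ce^{-R/C}$ be the bound in (6). Take $(x,y)\in G_\phi$ with $y\in B(y_0,3)$. The function
$$z\mapsto\phi'(z)-\langle x,z-y\rangle+\tfrac12|z-y|^2$$
is larger on the sphere $|z-y|=2\sqrt\epsilon$ than at $y$. Its minimiser $y_1$ therefore lies inside this sphere, and $(x+y-y_1,y_1)\in G_{\phi'}$. If $\operatorname{dist}(x,N)>2\sqrt\epsilon$, this point lies in $L'$.

By $\sigma$-symmetry, every point of $L$ over $B(y_0,3)$ with $\operatorname{dist}(x,N)>2\sqrt\epsilon$ is within $C\sqrt\epsilon$ of $L'$.

The form $\beta$ vanishes on the plane $dx=0$. By compactness, every calibrated plane therefore contains a unit vector on which $|dx|$ is at least a positive dimensional constant. Start at any remaining point of $L$ over $B(y_0,2)$, and follow the geodesic in such a direction for time $C\sqrt\epsilon$. The second fundamental form is bounded, so for small $\epsilon$ we reach a point with $\operatorname{dist}(x,N)>2\sqrt\epsilon$.

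Hence $|\mathbf n|\le C\sqrt\epsilon$ over $B(y_0,2)$. Interpolation with the $C^{2k}$ bound gives $\|\mathbf n\|_{C^k}\le C_k\epsilon^{1/4}$ over $B(y_0,1)$. This proves (b). ∎

**The ends.** Let $(A,c)$ be separated, with $\dim P=n$. For each unit vector $z$, the maximisers of $\langle\cdot,z\rangle$ on $A$ lie in a facet of $P$. By compactness of the sphere and scaling, every $y$ with $|y|$ large has a facet $P'$ such that $\psi=\psi'$ on $B(y,|y|/C)$, where $c'=c|_{P'\cap N}$.

So Theorem C shows that near $y$, the submanifold $L$ is within $C_ke^{-|y|/C}$ in $C^k$ of the product example attached to that facet. Here the constants may depend on $c$.

## 6. Proof of Theorem A

Let $\psi$ define $\Gamma$, and let $f=\psi^*$, a convex piecewise linear function on $P$. Replacing the data by $A=P\cap N$ and $c=f|_A$ does not change $\psi$.

The sets $E_a=\partial f(a)$, for $a\in A$, are nonempty and cover $V$. The hypersurface $\Gamma$ is the set of points lying in at least two of them. In the periodic case, $f-q$ is $N'$-periodic, and the $E_a$ are compact with $E_{a+m}=E_a+Qm$ for $m\in N'$.

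Define $c^t=\tau f+p$ on $A$ as follows.

- In the finite case, take $\tau=t$ and $p=\frac{\mu+1}2|x|^2$.
- In the periodic case, fix $s>0$ with $\Theta(sQ)>\theta$. For $t>s$, take $\tau=t-s$ and $p=sq$.

These data are admissible, since $p$ plus an affine minorant of $\tau f$ is a competitor. Let $L_t,u_t,\phi_t,\psi_t,K_a^t$ be the associated objects.

By Lemma 3(ii),
$$\tau E_a+Dp(a)\subset\operatorname{int}K_a^t\qquad\text{for every }a\in P\cap N. \tag{7}$$
So $A^\circ=P\cap N$. By Theorem B, $L_t$ is a properly embedded analytic special Lagrangian, diffeomorphic to the connected manifold $\mathbb D(P,P\cap N)$.

We also have, uniformly in $t$,
$$|\psi_t(y)-t\psi(y/t)|\le C,\qquad0\le\phi_t-\psi_t\le C. \tag{8}$$
The first bound holds because $c^t-tf$ is uniformly bounded. The second is (2) in the finite case. In the periodic case it holds because $\tau f+p$ is a competitor and is at least $tf-C$.

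**(a)** There is a constant $C_0$ such that $|\tau z+Dp(a)-tz|\le C_0$ for all $a\in A$ and $z\in E_a$. In the finite case the left side is $(\mu+1)|a|$. In the periodic case it is $s|Dq(a)-z|$, which is bounded by periodicity. So (7) gives
$$tE_a\subset K_a^t+\overline B(0,C_0).$$

If $\operatorname{dist}(y,t\Gamma)>C_0$, then a ball about $y$ of radius larger than $C_0$ lies in some $tE_a$. Separation by a hyperplane forces $y\in\operatorname{int}K_a^t$. So $y$ is not in the amoeba.

If $y\in t\Gamma$, then $\overline B(y,C_0)$ meets two members of the disjoint, locally finite family of closed sets $K_a^t$. Being connected, this ball meets the complement of their union, which lies in the amoeba.

**(b)** By (8), $w_t(z)=\phi_t(tz)/t$ converges uniformly to $\psi$. Write $\beta=\beta_1+\beta_3+\cdots$, where $\beta_j$ collects the terms with $j$ factors $dx$. The map $(x,y)\mapsto(x,y/t)$ carries $G_{\phi_t}$ to $G_{w_t}$. So for $\chi\in C_c^\infty(V)$,
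$$t^{1-n}\int_{L_t}\chi(y/t)\,d\mathcal H^n=2\,G_{w_t}\big(\chi\,(\beta_1+t^{-2}\beta_3+\cdots)\big)\longrightarrow2\,G_\psi(\chi\beta_1).$$
Here we use that $x$ is uniformly bounded on $G_{w_t}$ over $\operatorname{spt}\chi$.

For smooth convex $w$ we have $G_w(\chi\beta_1)=\int\chi\,\Delta w=\int w\,\Delta\chi$. By approximation, $G_\psi(\chi\beta_1)=\int\psi\,\Delta\chi$. This proves (b).

**(c)** For $b\in A$, put $g_b(z)=\psi(z)-\langle b,z\rangle+f(b)\ge0$. Since $\Gamma$ is smooth, for each $z$ the set $\{b:g_b(z)=0\}$ is the vertex set of a simplex of the triangulation.

We claim that there is $\epsilon>0$ such that each $z\in V$ has an $n$-simplex $\Sigma$ of the triangulation with
$$g_b\ge\epsilon\ \text{ on }B(z,\epsilon)\qquad\text{for all }b\in A\setminus\Sigma .$$
In the periodic case this follows from compactness of $V/QN'$, because $g_b\to\infty$ locally uniformly as $|b|\to\infty$.

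In the finite case, let $J\subset A$ be contained in no simplex. Then $\max_{b\in J}g_b$ is a positive polyhedral convex function, so it attains a positive minimum. There are finitely many such $J$, and the $g_b$ are Lipschitz. The claim follows.

By (8), for large $t$ only the vertices of $\Sigma$ contribute to $\psi_t$ on $B(tz,\epsilon t)$. Any function on the vertices of a unimodular simplex is the restriction of an affine function. So $c^t|_{\Sigma\cap N}$ is separated, and by Theorem B(e) its submanifold is a translate of Li's pair of pants for $\Sigma$.

There are finitely many simplices up to lattice translation. Theorem C(b), with $R=\epsilon t$ and the bound (8), proves (c).

**(d)** The function $c^t-tq$ is $N'$-periodic. If $v$ is a competitor and $m\in N'$, then so is $v(x+m)-tq(x+m)+tq(x)$, because the added term is affine. Hence $u_t-tq$ is $N'$-periodic, and
$$Du_t(x+m)=Du_t(x)+tQm .$$
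Since $m\equiv-m$ modulo $2N$, both sheets of $L_t$ are invariant under translation by $(m,tQm)$. So $L_t$ descends to a compact embedded special Lagrangian in the stated torus.

By Theorem B(b), the quotient is $\mathbb D(V,N)/N'$. This is the double of the torus $V/N'$ with $[N:N']$ disjoint open balls removed, which is the stated connected sum. ∎
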